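\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,longtable,hyperref}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\hH}{\hat{\operatorname{H}}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fQ}{\mathfrak Q}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
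\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\title[Rational equivalence on multinorm varieties]{On the obstruction to the Hasse principle for rational equivalence on multinorm varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the obstruction to the local-global principle for rational equivalence of zero-cycles on any multinorm variety over a number field, whether or not it has global or local points. The answer is given in terms of Galois groups and extends Macedo's description of the obstructions to the Hasse principle and to weak approximation. We deduce it from the injectivity of the characteristic map for every torsor under a torus over a $p$-adic field or a number field. In particular, the exact sequence conjectured by Colliot-Th\'el\`ene and Sansuc for rational surfaces holds for toric varieties of all dimensions.
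\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L_1,\dots,L_n$ be finite extensions of a number field $K$. Each $c\in K^*$ gives a \emph{multinorm equation}
\begin{equation}\label{eq:Yc}
Y_c:\ \prod_{i=1}^n \Nm_{L_i/K}(\Xi_i)=c .
\end{equation}
The variety $Y_c$ is a torsor under the torus $T=Y_1$, and we write $X_c$ for a smooth projective compactification of it. The group $\Sha(T)$ measures the failure of the Hasse principle for these equations. It is tied to the defect of weak approximation $A(T)$ by Voskresenski\u{\i}'s sequence \cite[\S11.6]{Vosk}
\begin{equation}\label{eq:Vosk}
0\to A(T)\to \HH^1(K,\Pic\overline{X}_1)^\vee\to\Sha(T)\to0 .
\end{equation}
Many families of fields have been treated individually (see \cite{DW,BLP,Lee,LOY}). For arbitrary $L_i$, Macedo \cite[Theorem 3.7]{Mac} expressed the three terms of \eqref{eq:Vosk} through the local and global Galois groups.

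These three groups are the right-hand end of a longer, conjectural, sequence. Let $X$ be a smooth projective geometrically rational variety, $A_0(X)$ its Chow group of zero-cycles of degree zero, and $S$ the torus with character group $\Pic\overline X$. The \emph{obstruction to the Hasse principle for rational equivalence} is
$$\Sha A_0(X)=\ker\Big(A_0(X)\to\prod_v A_0(X_{K_v})\Big).$$
Colliot-Th\'el\`ene and Sansuc \cite{CTS81} studied a characteristic map $\Phi\colon A_0(X)\to\HH^1(K,S)$. For surfaces, their Conjecture A predicts that it induces an exact sequence
\begin{equation}\label{eq:CTS}
0\to\Sha(S)\to A_0(X)\to\bigoplus_v A_0(X_{K_v})\to\HH^1(K,\Pic\overline X)^\vee .
\end{equation}
The earlier results closest to ours are the following.
\begin{enumerate}
\item For rational surfaces over $p$-adic fields and number fields, $\Phi$ is injective \cite{CT83}. Salberger \cite{Sal} proved \eqref{eq:CTS} for conic bundles over $\PP^1$.
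\item If $X$ compactifies a torus of dimension at most $3$, then $\Phi$ is bijective (Merkurjev \cite{Mer}).
\item If $X$ compactifies a connected linear group over a $p$-adic field, then $A_0(X)$ is finite up to its $p$-primary part (Colliot-Th\'el\`ene \cite{CT05}).
\item If $X$ compactifies a torsor under a torus, then \eqref{eq:CTS} is exact at the local term after the Chow groups are completed (Liang \cite{Liang}; see also \cite[\S1]{Wit}).
\end{enumerate}
The last result gives no information on $\Sha A_0(X)$. The second and third concern varieties with a rational point, so they do not apply to an equation \eqref{eq:Yc} that violates the Hasse principle.

Here we prove \eqref{eq:CTS} for every torsor under every torus, and compute its terms. Let $N/K$ be a finite Galois extension containing the $L_i$, with group $G$, and put $H_i=\Gal(N/L_i)$. Choose a finite set $V$ of places that contains the ramified ones and is so large that every cyclic subgroup of $G$ is conjugate to a decomposition group $G_v$ with $v\in V$. Set
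$$I=\ker\Big(\bigoplus_{i=1}^n\Z[G/H_i]\to\Z\Big),\qquad D_V=\bigoplus_{v\in V}\Z[G/G_v],\qquad I_V=\ker(D_V\to\Z).$$
For a $G$-lattice $M$, define the finite group
\begin{equation}\label{eq:h}
\fh(M)=\HH_1(G,I\otimes M)\Big/\sum_{B\le G}\Cor_B^G\big(I^B\otimes\HH_1(B,M)\big),
\end{equation}
and consider the induced maps $\fh(I_V)\xrightarrow{\iota}\fh(D_V)\xrightarrow{\varepsilon}\fh(\Z)$. Our main result (Theorem \ref{thm:main}) states that $A_0(X_c)$ is finite and that
$$\Sha A_0(X_c)\cong\ker\iota\qquad\text{for every }c\in K^*.$$
If \eqref{eq:Yc} is everywhere locally soluble, the theorem gives an exact sequence
$$0\to\Sha A_0(X_c)\to A_0(X_c)\to\bigoplus_vA_0(X_{c,K_v})\to\HH^1(K,\Pic\overline X_c)^\vee\to\Sha(T)\to0$$
and identifies it, term by term, with
$$0\to\ker\iota\to\fh(I_V)\to\fh(D_V)\to\fh(\Z)\to\coker\varepsilon\to0 .$$
The groups computed by Macedo are $\im\varepsilon$, $\fh(\Z)$ and $\coker\varepsilon$. The passage from the cohomology of $S$ to Galois groups rests on \cite{Tate} and \cite{CTS77}; what is new is the computation of the Chow groups.

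In Section \ref{sec:local} we show that $\Phi$ is injective over $p$-adic fields. The required rational equivalences come from local duality applied to the Jacobians of explicit curves. In Section \ref{sec:global} we pass to number fields. There the missing rational point is replaced by a Weil restriction of a Severi--Brauer variety, whose zero-cycles are controlled by an auxiliary multinorm equation. Section \ref{sec:app} contains some consequences.

Two questions are left open. We do not treat global function fields. At a place $v$ where \eqref{eq:Yc} is insoluble, we embed $A_0(X_{c,K_v})$ in $\fh(\Z[G/G_v])$ but give no closed formula for the image.

\subsection*{Notation}
All fields have characteristic zero. For a torus $T$ over a field $k$ and a finite \'etale $k$-algebra $E$ we write:

\begin{longtable}{p{1.8cm} p{13cm}}
$\Gamma_k$ & the Galois group of an algebraic closure $\overline k/k$\\
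$\widehat T$, $T_*$ & the lattices of characters and cocharacters of $T$\\
$\Nm$ & the norm map $T(E)\to T(k)$\\
$\Sha(T)$ & the kernel of $\HH^1(k,T)\to\prod_v\HH^1(k_v,T)$, for a number field $k$\\
$\A_k$, $C_k$ & the ad\`ele ring and the id\`ele class group of a number field $k$
\end{longtable}

\noindent Tate cohomology is denoted by $\hH^i$ and the Pontryagin dual by $^\vee$. An extension \emph{splits} a torsor if the torsor has a point over it.

\section{The characteristic map}\label{sec:char}

Throughout, $T$ is an arbitrary torus, split by a finite Galois extension $N$ with group $G$, and $Y$ is a torsor under $T$. Since $A_0$ is a birational invariant of smooth projective varieties, we are free to choose the compactification $X$ of $Y$. We take the twist by $Y$ of the smooth projective toric variety attached to a $G$-stable fan \cite{CTHS}.

We have $\widehat T=\overline k[Y]^*/\overline k^*$. Let $\widehat P$ be the permutation lattice of divisors supported on $\overline X\setminus\overline Y$, and let $\widehat S=\Pic\overline X$. The sequence of $G$-lattices $0\to\widehat T\to\widehat P\to\widehat S\to0$ does not depend on $Y$. Its dual
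$$1\to S\to P\xrightarrow{\,q\,}T\to1$$
is a flasque resolution, which means that $\HH^1(B,S_*)=0$ for all $B\le G$ \cite{CTS77}. By Hilbert's Theorem 90, over any extension $k$ of the ground field we have $\HH^1(k,S)=T(k)/q(P(k))$, and $\HH^1(k,T)\to\HH^2(k,S)$ is injective.

Evaluating $\overline k[Y]^*$ on a zero-cycle $z$ of degree zero on $Y_k$ gives a point $\nu(z)\in T(k)$. Every class in $A_0(X_k)$ is represented by such a cycle. The characteristic map of \cite{CTS81} is, up to a sign convention,
$$\Phi\colon A_0(X_k)\to\HH^1(k,S),\qquad z\mapsto\nu(z)\bmod q(P(k)).$$
It commutes with restriction and corestriction.

We shall need to remember both the fields of definition of points and a lift of $\nu(z)$ to $P$. A \emph{formal cycle} over $k$ is an element of the free abelian group on the isomorphism classes $[k',y]$, where $k'/k$ is a finite field extension and $y\in Y(k')$. For an \'etale algebra $E$ and $y\in Y(E)$, we write $[E,y]$ or $[y]$ for the sum over the factors of $E$. A formal cycle has an underlying zero-cycle, through which we define its degree, $\nu$ and $\Phi$.

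\begin{definition}
A \emph{pair} over $k$ is a couple $(z,u)$, where $z$ is a formal cycle of degree zero and $u\in P(k)$ satisfies $q(u)=\nu(z)$. Pairs form an abelian group. We single out two kinds.
\begin{enumerate}
\item A \emph{move} is a pair $([E,q(a)y]-[E,y],\Nm a)$ with $y\in Y(E)$ and $a\in P(E)$.
\item Let $C$ be a smooth projective connected curve over $k$, $\varphi\colon C\to X$ a morphism, and $f$ a non-constant function on $C$ whose zeros and poles are simple and lie in $\varphi^{-1}(Y)$. Let $W(f)\in P(k)$ be the homomorphism $D\mapsto f(\varphi^*D)$ on $\widehat P$. By Weil reciprocity,
$$\Big(\sum_{Q\in C}\operatorname{ord}_Q(f)\,[k(Q),\varphi(Q)],\ W(f)\Big)$$
is a pair. We call it \emph{principal}.
\end{enumerate}
We denote by $\fQ(k)$ the group of pairs modulo moves and principal pairs.
\end{definition}

For $y\in Y(E)$ and $y'\in Y(E')$, we write $y\approx_u y'$ if there are an isomorphism $E\cong E'$ and an element $a\in P(E)$ with $y=q(a)y'$ and $\Nm a=u$.

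The cycle of a principal pair is rationally equivalent to zero. So is the cycle of a move, because $P$ is open in an affine space. Hence \emph{if $\fQ(k)=0$, then $\Phi$ is injective over $k$}.

\begin{lemma}\label{lem:transfer}
For a finite extension $k_1/k$, the composite of restriction and corestriction $\fQ(k)\to\fQ(k_1)\to\fQ(k)$ is multiplication by $[k_1:k]$. The group $\fQ(k)$ is killed by $[Nk:k]$.
\end{lemma}

\begin{proof}
Let $y\in Y(k')$ and let $k''/k'$ have degree $d$. Then $([k'',y]-d[k',y],1)$ is principal. To see this, map $\PP^1_{k'}$ constantly to $y$, and divide an irreducible polynomial defining $k''$ by $d$ distinct linear polynomials. The first assertion follows. If $N\subset k$, then $Y(k)\neq\emptyset$ and $q$ is onto over every extension of $k$. Moves and the relation just found then reduce any pair to $(0,s)$ with $s\in S(k)$, and this is a move.
\end{proof}

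Over a $p$-adic field, a finite \'etale cover has isomorphic fibres over nearby points, and the isomorphisms can be chosen continuously. We use this without comment when applying the next lemma.

\begin{lemma}\label{lem:close}
Let $E\ne0$ be an \'etale algebra over a $p$-adic field $F$ and let $y_0\in Y(E)$. If $([E,y]-[E,y'],u)$ is a pair with $y,y'$ close enough to $y_0$ and $u$ close enough to $1$, then $y\approx_u y'$ by way of the identity of $E$.
\end{lemma}

\begin{proof}
As $q$ is smooth, $y=q(a)y'$ with $a$ close to $1$. Then $u/\Nm a$ is an element of $S(F)$ close to $1$. It therefore lies in the open subgroup $\Nm S(E)$, and we correct $a$ accordingly.
\end{proof}

We also recall the Tate--Nakayama theorem \cite{Tate}. Let $M$ be a $G$-lattice. Cup product with the fundamental class identifies $\hH^{i-2}(G,M)$ with $\hH^i(G,M\otimes N^*)$ for local fields, and with $\hH^i(G,M\otimes C_N)$ for number fields. The maps from local to global groups correspond to corestrictions. As $S$ is flasque, it follows that $\HH^1(F,S)=0$ for a local field $F$ over which $G$ is cyclic.

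\begin{lemma}\label{lem:disjoint}
Let $F$ be a $p$-adic field or a number field, let $G=\Gal(N/F)$, and let $F'/F$ be finite and linearly disjoint from $N$. The norm from $NF'$ to $N$ commutes with the Tate--Nakayama isomorphisms for $NF'/F'$ and $N/F$. In particular, in the $p$-adic case:
\begin{enumerate}
\item $\Cor\colon\HH^1(F',S)\to\HH^1(F,S)$ is bijective;
\item the class of $Y$ in $\HH^1(F',T)$ has the same order as $[F':F]\cdot[Y]\in\HH^1(F,T)$;
\item $S(F)=\Nm S(F')\cdot\Nm S(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\HH^2$ the norm induces the corestriction from $F'$ to $F$. This preserves invariants, so it carries one fundamental class to the other. The norm is thus bijective on the groups $\hH^i$ above. Apply this to $(M,i)=(S_*,1)$, $(T_*,1)$ and $(S_*,0)$.
\end{proof}

\section{Rational equivalence over local fields}\label{sec:local}

The aim of this section is to prove that $\fQ(F)=0$ for a $p$-adic field $F$. We fix a uniformizer $\pi$ of $F$, and the valuation $v$ on $\overline F$ with $v(\pi)=1$. We let $N/F$ be a finite Galois extension splitting $S$, $P$ and $T$, which we enlarge when convenient. Its group is $G$, its degree is $m$ and its ramification index is $e$.

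\begin{definition}\label{def:linked}
Two non-zero \'etale $F$-algebras $E^+,E^-$, both split by $N$, are \emph{linked} if the following data exist:
\begin{enumerate}
\item a smooth projective geometrically connected curve $C/F$ and a function $f$ with divisor $\Omega^+-\Omega^-$, where the $\Omega^\pm\cong\Spec E^\pm$ are disjoint;
\item a $G$-homomorphism $r\colon\Div(C_N)\to(\Z/m)[\Omega]$, where $\Omega=\Omega^+(N)\sqcup\Omega^-(N)$, which fixes each point of $\Omega$, preserves degrees modulo $m$, and sends principal divisors to multiples of $\Omega^+-\Omega^-$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:linked}
If $E^+$ and $E^-$ are linked, every pair $([E^+,y^+]-[E^-,y^-],u)$ vanishes in $\fQ(F)$.
\end{proposition}

\begin{proof}
Let $J$ be the Jacobian of $C$ and $J_\Omega$ the generalized Jacobian with modulus $\Omega$ \cite{Serre}. Let $\OO$ be the semilocal ring of $\overline C$ at $\Omega$, and $\OO^1\subset\OO^*$ the group of functions equal to $1$ on $\Omega$. Then $J_\Omega(\overline F)=\Div^0(\overline C\setminus\Omega)/\OO^1$, and $J_\Omega$ is an extension of $J$ by the torus $T_\Omega$ with points $(\overline F^*)^\Omega/\overline F^*$.

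Evaluation of $f$ defines a homomorphism $f\colon J_\Omega\to\Gm$. By Weil reciprocity it restricts to the character $\Omega^+-\Omega^-$ on $T_\Omega$. Its kernel $J'$ is an extension of $J$ by the torus $T'$ with character lattice
$$\Lambda=\Z[\Omega]^{\deg 0}/\Z(\Omega^+-\Omega^-).$$
The $1$-motive dual to $J'$ is $[\Lambda\to J]$, where the map takes a divisor to its class (up to sign).

\medskip
\textbf{Claim:} The map $\HH^1(F,S_*\otimes T')\to\HH^1(F,S_*\otimes J')$ is zero.

\textbf{Proof:} The map $r$ induces a $G$-homomorphism $J(N)\to\Lambda/m$ whose composite with $\Lambda\to J(N)$ is the projection. The group $\HH^1(F,\widehat S\otimes\Lambda)=\HH^1(G,\widehat S\otimes\Lambda)$ is killed by $m$, so it injects into $\HH^1(G,\widehat S\otimes\Lambda/m)$. It therefore injects into $\HH^1(G,\widehat S\otimes J(N))$, and by inflation into $\HH^1(F,\widehat S\otimes J)$. Hence
$$\HH^0(F,[\widehat S\otimes\Lambda\to\widehat S\otimes J])\to\HH^1(F,\widehat S\otimes\Lambda)$$
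is zero. For a $1$-motive $\mathcal M$ over $F$ with dual $\mathcal M^*$, the group $\HH^1(F,\mathcal M)$ is functorially dual to the profinite completion of $\HH^0(F,\mathcal M^*)$ \cite[Theorem 0.1]{HS}. The displayed map is the transpose of the one in the claim.

\medskip
The points $y^\pm$ give an equivariant map $y\colon\overline F[Y]^*\to(\overline F^*)^\Omega$, and so a map $\overline y\colon\widehat T\to T_\Omega(\overline F)$. The condition defining a pair says that $u\colon\widehat P\to\overline F^*$ extends $f\circ\overline y$. As $\widehat S$ is free, $\overline y$ extends to a group homomorphism $\rho_0\colon\widehat P\to T_\Omega(\overline F)$ with $f\circ\rho_0=u$. The coboundary of $\rho_0$ takes values in $\Hom(\widehat S,T'(\overline F))$. By the claim, we can correct $\rho_0$ by an element of $\Hom(\widehat S,J'(\overline F))$ to get an \emph{equivariant} map $\rho\colon\widehat P\to J_\Omega(\overline F)$ that extends $\overline y$ and satisfies $f\circ\rho=u$.

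Hilbert's Theorem 90 for semilocal rings and the Chinese remainder theorem give $\HH^1(F',\OO^1)=0$ for every finite $F'/F$. Since $\widehat P$ is a permutation lattice, $\rho$ lifts to an equivariant map $\widetilde\rho\colon\widehat P\to\Div(\overline C\setminus\Omega)$. For each $\chi\in\overline F[Y]^*$ there is now a unique function in $\OO^*$ with divisor $\widetilde\rho(\dv\chi)$ and with values $y(\chi)$ on $\Omega$. By uniqueness, this defines an equivariant homomorphism $\overline F[Y]^*\to\OO^*$ that fixes the constants. Such a homomorphism is a rational map from $C$ to $Y$ over $F$, which here restricts to $y^\pm$ on $\Omega^\pm$. Extend it to $\varphi\colon C\to X$.

The principal pair of $(C,\varphi,f)$ differs from the given pair by $(0,W(f)/u)$. The map $\varphi^*-\widetilde\rho$ vanishes on $\widehat T$, so it is an equivariant map $\widehat S\to\Div(\overline C\setminus\Omega)$. This amounts to finitely many closed points $Q$ of $C$, each with a cocharacter $\lambda_Q$ of $S$ defined over $F(Q)$. We have $W(f)/u=\prod_Q\Nm\lambda_Q(f(Q))$. The smooth variety $X$ has a point over the local field $F(Q)$, so $Y$ has one too. Therefore $(0,W(f)/u)$ is a sum of moves.
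\end{proof}

We construct linked algebras separately in the tame and the wild case.

\begin{lemma}\label{lem:tame}
Let $N/F$ be tamely ramified and let $E^\pm$ be algebras of the same degree $d\geq1$, both split by $N$. If the residue field of $F$ is large enough in terms of $d$, then $E^+$ and $E^-$ are linked.
\end{lemma}

\begin{proof}
Let $t$ be a variable and $\pi_N$ a uniformizer of $N$. Put $M=em$, $s=t^M/\pi$ and $\sigma=t^m/\pi_N$, so that $s/\sigma^e\in\OO_N^*$. Write the factors of $E^+$ as $U_j(\varpi_j)$, where $U_j/F$ is unramified and $\varpi_j^{e_j}=u_j\pi$ for a unit $u_j$ of $U_j$. Choose $\theta_j\in\OO_{U_j}$ generating the residue extension, such that the residues of the $\theta_j$ are pairwise non-conjugate. Set
$$\Theta^+(x)=\prod_j\Nm_{U_j/F}\big((x-\theta_j)^{e_j}-s/u_j\big)\in\OO_F[s][x].$$
The roots of $\Theta^+$ are the conjugates of the elements $\theta_j+t^{M/e_j}/\varpi_j$. They lie in $\OO_N[\sigma]$ and form a $G$-set isomorphic to $(\Spec E^+)(N)$. The difference of two of them is a power of $\sigma$ times a unit of $\OO_N[[\sigma]]$. Define $\Theta^-\in\OO_F[s^{-1}][x]$ from $E^-$ in the same way, with $u_j/s$ in place of $s/u_j$.

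Let $b$ be a large integer. Apply the Chinese remainder theorem in the semilocal ring of the projective $s$-line over $\OO_F$ at the points $0,1,\infty$ of its special fibre. We obtain a monic polynomial $\Theta$ of degree $d$ over this ring such that
$$\Theta\equiv\Theta^\pm\pmod{s^{\pm b}\OO_F[[s^{\pm1}]]}$$
and $\Theta\bmod\pi$ is Eisenstein at $s=1$. By Hensel's lemma, each root of $\Theta^\pm$ is congruent, modulo a high power of $\sigma^{\pm1}$, to a unique root $x_\omega\in\OO_N[[\sigma^{\pm1}]]$ of $\Theta$. The new roots form the same $G$-sets as the old ones and have the same differences up to units.

Let $w$ be the valuation on $N(t)$ given by $w(\sum a_it^i)=\min_i(v(a_i)+i/M)$. Its residue field is the rational function field in $\sigma$ over the residue field of $N$. As $p\nmid e$, the reduction of $\Theta$ is still Eisenstein at the places above $s=1$. So $\Theta$ is irreducible over $N(t)$, and $w$ has a \emph{unique} extension to the field it defines.

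Let $C$ be the smooth projective curve with function field $F(t)[x]/(\Theta)$, and let $f=t$. The roots $x_\omega\in N((t^{\pm1}))$ show that the fibres of $f$ over $0$ and $\infty$ are $\Spec E^+$ and $\Spec E^-$. In particular the connected curve $C_N$ has a rational point, so $C$ is geometrically connected. The points of $C(\overline F)$ with $v(t)>1/M$ form a disjoint union of sheets $U_\omega=\{(t,x_\omega(t))\}$, one through each $\omega\in\Omega^+(N)$. The same holds for $v(t)<1/M$ and $\Omega^-$.

For a closed point $R$ of $C_N$, put $r(R)=\deg(R)\,\omega$ if $R\subset U_\omega$, and $r(R)=0$ if $v(t(R))=1/M$. In the second case $m$ divides $\deg R$, so $r$ preserves degrees modulo $m$.

It remains to compute $r$ on principal divisors. Let $g=\sum a_it^i$ be a non-zero element of $N[t]\cdot\OO_N[[\sigma]]$. The numbers $v(a_i)+i/M\in\frac1M\Z$ have a minimum $w(g)$. By the Newton polygon, the number of zeros of $g$ with $v(t)>1/M$ is the least index $i$ at which the minimum is attained. Since $Mv(a_i)\in m\Z$, this index is congruent to $Mw(g)$ modulo $m$. For $h\in N(C)^*$ and $\omega\in\Omega^+(N)$, the function $h(t,x_\omega)$ is a quotient of two such series. By uniqueness, its valuation is $w(h)$ whatever $\omega$ is. The same argument with $1/t$ applies to $\Omega^-$, with the opposite sign. Thus $r(\dv h)\equiv Mw(h)(\Omega^+-\Omega^-)\pmod m$.
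\end{proof}

When $\mu_p\subset F$, we write $F_a=F[x]/(x^p-a)$ for $a\in F^*$.

\begin{lemma}\label{lem:wild}
Assume that $\mu_p\subset F$ and that $G$ is a $p$-group. Let $a,c\in F^*\cap N^{*p}$ with $p\nmid v(c)$. Then $F_a$ and $F_{ac}$ are linked.
\end{lemma}

\begin{proof}
Put $v_*=pv(p)/(p-1)\in p\Z$. Multiplying $c$ by a $p$-th power, we may assume that $\kappa=v(c)$ exceeds $v_*$. Let $M$ be a large power of $p$, and let $C$ be the smooth projective model of
$$x^p=a(1+w),\qquad w=ct^M.$$
The fibres of $f=t$ over $0$ and $\infty$ are $\Spec F_a$ and $\Spec F_{ac}$. The points with $v(w)>v_*$ form $p$ disjoint sheets $x=\alpha(1+w)^{1/p}$, where $\alpha^p=a$ and the root is given by the binomial series. The equation $(x/t^{M/p})^p=ac(1+w^{-1})$ likewise divides the points with $v(w)<-v_*$ into $p$ sheets. We again write $U_\omega$ for the sheet through $\omega\in\Omega$.

\medskip
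\textbf{Claim:} For large $M$, every closed point of $C_N$ with $0<|v(w)|\le v_*$ has degree divisible by $p$.

\textbf{Proof:} Let $F^{\rm t}$ be the maximal tame extension of $F$, whose value group is $\Z_{(p)}$. Put $N^{\rm t}=NF^{\rm t}$ and $g=[N^{\rm t}:F^{\rm t}]$. A point of degree prime to $p$ has its coordinates in $N^{\rm t}$. Then $1+w^{\pm1}$ is a $p$-th power in $N^{\rm t}$, where the sign is that of $v(w)$.

Every element of $N^{\rm t}$ is a series in some $\pi_N^{1/j}$ with $p\nmid j$, whose coefficients are Teichm\"uller representatives. An element $\tau\in\Gal(N^{\rm t}/F^{\rm t})$ fixes the coefficients and multiplies $\pi_N^{1/j}$ by a unit congruent to $1$ modulo $\pi_N$. Hence $\tau(t)/t\equiv1$, and so $t^g/\Nm_{N^{\rm t}/F^{\rm t}}(t)\equiv1\pmod{\pi_N}$. Put $w_0=c\,(\Nm t)^{M/g}\in F^{\rm t}$. For $M$ large, independently of the point, we get $v(w/w_0-1)>v_*$. So $1+w_0^{\pm1}$ is also a $p$-th power in $N^{\rm t}$, and its class lies in the finite group
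$$\Delta=\big(F^{{\rm t}*}\cap (N^{{\rm t}*})^p\big)/(F^{{\rm t}*})^p .$$
Moreover $v(w_0)\in\kappa+(M/g)\Z_{(p)}$ is a unit of $\Z_{(p)}$. In particular $|v(w_0)|<v_*$.

Now let $\eta,\eta'\in F^{\rm t}$ have valuations in $(0,v_*)$ that are units of $\Z_{(p)}$, and suppose that $(1+\eta)/(1+\eta')=\xi^p$ with $\xi\in F^{\rm t}$. If $v(\eta)\ne v(\eta')$, then $v(\xi^p-1)$ is the smaller of the two. But a value $v(\xi^p-1)$ below $v_*$ equals $pv(\xi-1)$, which is not a unit. So $v(\eta)=v(\eta')$.

It follows that $v(w_0)$ lies in a finite subset of $(-v_*,v_*)$ that depends only on $\Delta$. This set does not contain $\kappa$, so it misses $\kappa+(M/g)\Z_{(p)}$ for large $M$. This contradiction proves the claim.

\medskip
For a closed point $R$ of $C_N$, define $r(R)\in\Z[\Omega]$ by
$$r(R)=\begin{cases}\deg(R)\,\omega&\text{if }R\subset U_\omega,\\ \frac1p\deg(R)\,\Omega^\pm&\text{if }0<\pm v(w(R))\le v_*,\\ 0&\text{if }v(w(R))=0.\end{cases}$$
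For $R\notin\Omega$ we have
\begin{equation}\label{eq:degw}
\deg(R)\,v(w(R))\equiv\deg(R)\,\kappa\pmod{M/e}.
\end{equation}
So for large $M$ the points with $v(w)=0$ have degree divisible by $pm$, and $r$ preserves degrees modulo $pm$.

Let $D=\dv h$ with $h\in N(C)^*$. The regions used to define $r$ are open. Replacing the zero and polar fibres of $h$ by nearby fibres therefore leaves $r(D)$ unchanged, and we may assume that $D$ avoids $\Omega$. Let $d_\omega$ be the degree of the part of $D$ in $U_\omega$. Take two points $\omega,\omega'$ of $\Omega^+(N)$, given by $x=\alpha$ and $x=\alpha'$. The function $(x-\alpha)/(x-\alpha')$ has divisor $M(\omega-\omega')$. Its valuation is $v(w)-v_*$ on $U_\omega$, is $v_*-v(w)$ on $U_{\omega'}$, and is $0$ elsewhere. Weil reciprocity and \eqref{eq:degw} give
$$(\kappa-v_*)(d_\omega-d_{\omega'})\equiv0\pmod{M/e}.$$
For large $M$, independently of $h$, we deduce that $d_\omega\equiv d_{\omega'}\pmod{pm}$. The same holds on $\Omega^-$, with the factor $\kappa+v_*$. Thus $r(D)\equiv i\,\Omega^++j\,\Omega^-\pmod{pm}$ for some integers $i,j$. Taking degrees gives $p(i+j)\equiv0\pmod{pm}$. So $r(D)\equiv i(\Omega^+-\Omega^-)\pmod m$, as required.
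\end{proof}

\begin{theorem}\label{thm:local}
For every $p$-adic field $F$ and every torsor $Y$ under an $F$-torus, we have $\fQ(F)=0$. In particular, $\Phi\colon A_0(X)\to\HH^1(F,S)$ is injective.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:transfer}, it is enough to treat a pair $(z,u)$ whose class has order a power of a prime $\ell$, and we may at any time replace $F$ by an extension of degree prime to $\ell$. Write $z=[E^+,y^+]-[E^-,y^-]$ with $E^\pm\neq0$. Enlarge $N$ so that it splits $E^\pm$ and contains $\mu_\ell$, and pass to the fixed field of a Sylow subgroup. Then $G$ is an $\ell$-group and $\mu_\ell\subset F$.

An unramified extension of large degree prime to $\ell$ leaves $G$ unchanged, and makes the residue field and $F^*/F^{*p}$ as large as we wish. If $\ell\ne p$, we conclude by Lemma \ref{lem:tame} and Proposition \ref{prop:linked}.

Let $\ell=p$. The group $\fQ$ is now $p$-primary over $F$ and over its finite extensions, and the next two claims hold over all these fields.

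\medskip
\textbf{Claim 1:} Every pair $(0,s)$ vanishes in $\fQ(F)$.

\textbf{Proof:} We may assume that $F$ has a Kummer extension $F'$ of degree $m$ that is linearly disjoint from $N$. By Lemma \ref{lem:disjoint}, $F'$ splits $Y$ and $s\in\Nm S(F')\Nm S(N)$. So $(0,s)$ is a sum of moves.

\medskip
The class of a pair therefore depends only on its cycle. We write $z\equiv z'$ if $z-z'$ is the cycle of a pair that vanishes in $\fQ$. This relation is compatible with sums and corestrictions. We also note a consequence of Lemma \ref{lem:disjoint}(1) and (2):
\begin{itemize}
\item[$(\dagger)$] if $y\in Y(F_a)$ and $F'/F$ is cyclic of degree $p$ and not contained in $N$, then there is $y'\in Y(F')$ with $\Phi([F_a,y]-[F',y'])=0$.
\end{itemize}

\textbf{Claim 2:} If $\Phi([F_a,y]-[F_b,y'])=0$, then $[F_a,y]\equiv[F_b,y']$.

\textbf{Proof:} Enlarge $N$ so that $a,b\in N^{*p}$. If $p\nmid v(b/a)$, apply Lemma \ref{lem:wild} and Proposition \ref{prop:linked}. Otherwise, we may assume that $F^*\not\subset N^{*p}$, and choose a uniformizer $c\notin N^{*p}$. By $(\dagger)$ there is $y''\in Y(F_{ac})$ with $\Phi([y]-[y''])=0$. The first case gives $[y]\equiv[y'']\equiv[y']$.

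\medskip
We prove $z\equiv0$ by induction on the $p$-part of the order of $[Y]\in\HH^1(F,T)$. Every field $F'\neq F$ occurring in $z$ is cyclic of degree $p$ over a subfield $F_0\supset F$.

Suppose first that $Y=T$. Claim 2, applied over $F_0$ and over $F$ with $b=1$, gives
$$[F',y]\equiv[F_0,\Nm y]+(p-1)[F_0,1],\qquad [F,y]+[F,y']\equiv[F,yy']+[F,1].$$
Using these repeatedly, we reach $z\equiv[F,y]-[F,1]$. Since $\Phi(z)=0$, this is the cycle of a move.

Suppose now that $Y(F)=\emptyset$. We may assume that $F$ has a cyclic extension $F_1\not\subset N$ of degree $p$. By $(\dagger)$ and Claim 2 over $F_0$, each term $[F',y]$ of $z$ is equivalent to a term $[F_0F_1,y_1]$. So $z\equiv\Cor z_1$ for a formal cycle $z_1$ of degree zero over $F_1$. By Lemma \ref{lem:disjoint}, $\Phi(z_1)=0$ and $[Y]$ has smaller order over $F_1$. By induction $z_1\equiv0$, and hence $z\equiv0$.
\end{proof}

\begin{remark}\label{rem:real}
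Over $\mathbb R$ and $\mathbb C$ we have $\HH^1(\cdot,S)=0$. Any two points of $Y$ over the same field then differ by a move, so $A_0(X)=0$.
\end{remark}

\section{Rational equivalence over number fields}\label{sec:global}

From now on the ground field is a number field $K$, and $G=\Gal(N/K)$.

\subsection{A substitute for a rational point}

We first recall a case of the multinorm principle due to Demarche and Wei \cite[Theorem 1]{DW}, with a short proof.

\begin{lemma}\label{lem:DW}
Let $D'\neq0$ be an \'etale $K$-algebra split by a finite Galois extension $E/K$. Let $D/K$ be a finite extension linearly disjoint from $E$. Then the equations $\Nm_{D/K}(\xi)\Nm_{D'/K}(\xi')=c$ satisfy the Hasse principle.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the group of a finite Galois extension containing $D$ and $E$, and let $H$ and $B$ be the subgroups fixing these two fields. Then $B$ is normal and $HB=\mathcal G$. Let $\Omega'$ be the $\mathcal G$-set of $D'$ and put $M=\ker(\Z[\mathcal G/H]\oplus\Z[\Omega']\to\Z)$. By the theorems of Tate--Nakayama and Chebotarev, it suffices to show that $\HH_1(\mathcal G,M)$ is generated by corestrictions from cyclic subgroups.

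Both $H$ and $B$ have a fixed point in $\mathcal G/H\sqcup\Omega'$. So $M$ is a permutation module for each, and $\HH_1(H,M)$ and $\HH_1(B,M)$ are generated in the required way. The cokernel of $\HH_1(B,M)\to\HH_1(\mathcal G,M)$ is $\HH_1(\mathcal G/B,M_B)$. Here $M_B\cong\Z[\Omega']$, and $M\to M_B$ has the $H$-equivariant section $\omega\mapsto\omega-H$. As $H$ surjects onto $\mathcal G/B$, the group $\HH_1(H,M)$ surjects onto this cokernel.
\end{proof}

Let $L$ be an \'etale $K$-algebra. Call $\mathcal A\in\Br(L)$ \emph{admissible} if it is trivial at every place $w\mid v$ of $L$ with $L_w\ne K_v$. Let $Z$ be the Weil restriction to $K$ of a Severi--Brauer scheme of class $\mathcal A$, and let $m_v$ be the least common multiple of the local indices of $\mathcal A$ above $v$. For admissible $\mathcal A$ and finite $K'/K$, the Brauer--Hasse--Noether theorem gives
\begin{equation}\label{eq:Zsplit}
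Z(K')\neq\emptyset\iff m_v\text{ divides }[K'_w:K_v]\text{ for all }v\text{ and all }w\mid v .
\end{equation}
In this case $Z_{K'}$ is rational. Admissibility is preserved by finite extensions of $K$.

The next proof connects splitting fields by pencils, a method used by Chernousov and Merkurjev \cite{CM}.

\begin{proposition}\label{prop:Z}
If $\mathcal A$ is admissible, then $A_0(Z)=0$.
\end{proposition}

\begin{proof}
The group is torsion. We fix a prime $\ell$ and show that its $\ell$-primary part vanishes, by induction on the largest power $m=m(K)$ of $\ell$ dividing some $m_v$. Given a class, we pass to an extension of degree prime to $\ell$. We may then assume that $\mu_\ell\subset K$, that all the $m_v$ are powers of $\ell$, and that the class is supported on points whose residue fields are towers of cyclic extensions of degree $\ell$. If $m=1$, then $Z$ is rational. So let $m>1$.

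By \eqref{eq:Zsplit}, the degree of every closed point is divisible by $m$. Successive Kummer extensions, chosen non-split at the places with $m_v>1$, produce a point of degree $m$. Call a cyclic extension $F/K$ of degree $\ell$ \emph{good} if it is non-split at each $v$ with $m_v=m$, that is, if $m(F)=m/\ell$. By induction, $\CH_0(Z_F)$ is then infinite cyclic, generated by a class of degree $m/\ell$. Let $e(F)\in\CH_0(Z)$ be the corestriction of this class.

\medskip
\textbf{Claim 1:} The class $e_K=e(F)$ does not depend on the good extension $F$.

\textbf{Proof:} Let $F_1$ and $F_2$ be good, and suppose first that $m\ge\ell^2$. The places with $m_v=m$ are finite, and there $K_v$ has at least $\ell+1\geq3$ cyclic extensions of degree $\ell$. Choose $F_3$ non-split wherever $m_v>1$, and locally different from $F_1$ and $F_2$ wherever $m_v=m$. Then $m(F_iF_3)=m/\ell^2$ for $i=1,2$. So $e(F_i)$ and $e(F_3)$ are both the corestriction of a point of degree $m/\ell^2$ over $F_iF_3$.

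Now let $m=\ell$, $F_1=K(\sqrt[\ell]a)$ and $F_2=K(\sqrt[\ell]b)$. Both fields split $\mathcal A$, so $\mathcal A$ can be written as an $\ell$-symbol in two ways, $\mathcal A=(a,c)=(b,c')$ with $c,c'\in L^*$. We may multiply $c$ by norms from $L\otimes F_1$. By weak approximation, we can therefore prescribe $c$ modulo $\ell$-th powers at finitely many places, subject only to the local equalities $(a,c)=\mathcal A$. The same is true of $c'$.

Let $\Spec D$ be the Weil restriction to $K$ of $\Spec L[x]/(x^\ell-c)$. It is a torsor under $R_{L/K}\mu_\ell$, and $c$ is an $\ell$-th power in $L\otimes D$. Take $\xi\in D^*$ and put $d(t)=a\Nm_{D/K}(1+t(\xi-1))$. The projection formula gives $(d(t),c)=\mathcal A$ over $K(t)$. So the curve $x^\ell=d(t)$ maps rationally to $Z$, and its fibres at $t=0$ and $t=1$ give
$$e\big(K(\sqrt[\ell]a)\big)=e\big(K(\sqrt[\ell]{a\Nm\xi})\big).$$
Define $D'$ from $c'$ in the same way. It now suffices to choose $c$ and $c'$ so that $b/a\in\Nm D^*\cdot\Nm D'^*$.

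Let $v$ be a finite place with $m_v=\ell$. Neither $a$ nor $b$ is an $\ell$-th power in $K_v$. So there are $\gamma_v,\gamma'_v\in K_v^*$, independent modulo $\ell$-th powers, with $(a,\gamma_v)\ne0$ and $(b,\gamma_v')\ne0$. Because $\mathcal A$ is admissible, we can require $c$ to be a power of $\gamma_v$, and $c'$ a power of $\gamma'_v$, at each place of $L$ above $v$. The local norm groups of $D$ and $D'$ then contain those of $K_v(\sqrt[\ell]{\gamma_v})$ and $K_v(\sqrt[\ell]{\gamma'_v})$, which together generate $K_v^*$. At a real place with $m_v=\ell$, the number $b/a$ is positive, so it is a norm.

Fix such a $c'$, and a finite Galois extension $E\supset F_1$ of $K$ that splits $L$ and $D'$. At almost all places $b/a$ is a unit and $D'$ is unramified, so $b/a$ is a local norm from $D'$. At the finitely many places not yet covered we have $m_v=1$. There we require $c$ to be an $\ell$-th power, so that $D$ has a local factor of degree one. Finally, we prescribe $c$ at finitely many further places, totally split in $E$, so that the corresponding Frobenius translations generate $(R_{L/K}\mu_\ell)(\overline K)$. Then $\Gamma_E$ acts transitively on $(\Spec D)(\overline K)$, so $D$ is a field linearly disjoint from $E$. Lemma \ref{lem:DW} proves the claim.

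\medskip
\textbf{Claim 2:} If $K'/K$ is a tower of cyclic extensions of degree $\ell$, the class of any point of $Z(K')$ is a multiple of $e_K$.

\textbf{Proof:} We use induction on the length of the tower. Let $E/K$ be its first step. If $E$ is good, the claim follows from Claim 1. Otherwise $m(E)=m$, and the class in $\CH_0(Z_E)$ is a multiple of $e_E$. Let $F/K$ be good. A place $w\mid v$ of $E$ with $m_w=m$ has $m_v=m$ and $E_w=K_v$, so $EF/E$ is good. Hence $\Cor_{E/K}e_E$ is a corestriction from $EF$, and so from $F$. It is therefore a multiple of $e_K$.

\medskip
The given class is thus a multiple of $e_K$. As it has degree zero, it vanishes.
\end{proof}

\begin{lemma}\label{lem:j}
There is an admissible class $\mathcal A$ such that $Z$ admits a rational map $j\colon Z\dashrightarrow Y$, and such that $m_v=1$ at each real place with $Y(K_v)\ne\emptyset$.
\end{lemma}

\begin{proof}
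Let $\alpha\in\HH^2(K,S)$ be the image of $[Y]$. Consider the natural map
$$R_{L/K}\Gm:=\prod_{B\le G}R_{N^B/K}(S_*^B\otimes\Gm)\longrightarrow S .$$
It is surjective on cocharacters, so its kernel $S_1$ is a torus. Over $K_v$ the source has the factor $S_*^{G_v}\otimes\Gm$, which corresponds to places of $L$ of local degree one. The map $\HH^2(K_v,S_*^{G_v}\otimes\Gm)\to\HH^2(K_v,S)$ is surjective. For finite $v$ this is dual to the injectivity of $\widehat S^{G_v}\to\Hom(S_*^{G_v},\Z)$. For real $v$ it holds because $\HH^2(\mathbb R,S)=\hH^0(\Gamma_{\mathbb R},S_*)$. Choose lifts $\mathcal A_v$ of the $\alpha_v$ coming from these factors, with $\mathcal A_v=0$ whenever $\alpha_v=0$.

We use two facts from \cite[I.4.20, I.4.21]{Milne}. First, $\HH^3(K,S_1)$ injects into the sum of its real localizations. So $\alpha$ lifts to a class $\mathcal A'\in\Br(L)$, and the local differences $\mathcal A'-\mathcal A_v$ come from an element of $\bigoplus_v\HH^2(K_v,S_1)$. Second, the sequence
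$$\HH^2(K,S_1)\to\bigoplus_v\HH^2(K_v,S_1)\to\Hom(\widehat S_1^{\,G},\Q/\Z)$$
is exact. The summand at one finite place $v_0$, totally split in $N$, surjects onto the last group. We can therefore correct $\mathcal A'$ to a lift $\mathcal A$ of $\alpha$ that equals $\mathcal A_v$ at every $v\ne v_0$. As $v_0$ splits in $L$, this class is admissible. It dies over $K(Z)$, hence so do $\alpha$ and $[Y]$.
\end{proof}

\subsection{Injectivity of the characteristic map}

\begin{theorem}\label{thm:global}
For every torsor $Y$ under a torus over a number field $K$, the map $\Phi\colon A_0(X)\to\HH^1(K,S)$ is injective.
\end{theorem}

\begin{proof}
Replacing $Y$ by $Y\times\Gm^2$, we may assume that $\dim X\ge2$. Fix $Z$ and $j$ as in Lemma \ref{lem:j}, and a finite Galois extension $N'/K$ containing $N$ with $Z(N')\neq\emptyset$. Let $\Sigma$ be a non-empty finite set of finite places that contains those where $G_v$ is not cyclic or $m_v>1$.

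A class in $\ker\Phi$ is represented by a pair $(z,u)$. We improve this pair in three steps, without changing the class of $z$ in $A_0(X)$.

\medskip
\textbf{Claim 1:} We may assume that $(z,u)$ is a sum of moves over $K_v$ for each $v\in\Sigma$.

\textbf{Proof:} By Theorem \ref{thm:local}, the pair is a sum of moves and principal pairs over $K_v$. So let $(C,\varphi,f)$ define a principal pair over $K_v$. It suffices to find a principal pair over $K$ which, modulo moves, equals this one at $v$ and vanishes at the other places of $\Sigma$.

The data $(C,\varphi,f)$ are defined over a finitely generated subfield of $K_v$. They are thus a fibre of a family over a smooth $K$-variety $\mathcal B$, in which $f$ is a finite map to $\PP^1$, and its fibres over $0$ and $\infty$ are \'etale and map into $Y$. By Lemma \ref{lem:close}, the class of the associated pair modulo moves is locally constant on $\mathcal B(K_v)$. Points algebraic over $K$ are dense in $\mathcal B(K_v)$. We may therefore assume that the data are defined over a finite extension $K_1\subset K_v$ of $K$. Let $v_1$ be the induced place of $K_1$.

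Choose $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{GL}_2(K_1)$ close to the identity at $v_1$, and close to $\left(\begin{smallmatrix}1&0\\1&0\end{smallmatrix}\right)$ at all other places above $\Sigma$. Put $f'=(af+b)/(cf+d)$. At $v_1$, the pairs of $f'$ and $f$ differ by moves. At the other places, the zeros and the poles of $f'$ are both close to the zeros of $f$, and $W(f')$ is close to $1$. There the pair of $f'$ is a move, by Lemma \ref{lem:close}. Its corestriction to $K$ is the pair we need.

\medskip
\textbf{Claim 2:} We may assume that $z=[E^+,y^+]-[E^-,y^-]$ with $E^\pm\neq0$, and that $y^+\approx_uy^-$ over $K_v$ for each $v\in\Sigma$.

\textbf{Proof:} Write $z=[y^+]-[y^-]$. Over $K_v$ the pair is a single move $([q(a)y_v]-[y_v],\Nm a)$. Then $y^+\sqcup y_v$ is isomorphic to $y^-\sqcup q(a)y_v$, so $y^+\sqcup y_v\approx_uy^-\sqcup y_v$. This relation persists if we replace $y_v$ by a nearby point, or adjoin the same point to both sides. Each component of each $y_v$ can be approximated by a point over a number field that is dense in the corresponding local field. We adjoin all these global points to both $y^+$ and $y^-$.

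\medskip
\textbf{Claim 3:} We may assume in addition that $E^+$ is a field linearly disjoint from $N$, and that $E^-$ is an $N'$-algebra.

\textbf{Proof:} We apply Hilbert's irreducibility theorem to a linear system on a curve, as is customary for zero-cycles (compare \cite{Liang,Wit}). After a move over $K$, we may suppose that $y^-$ is a closed immersion. Let $d$ be its degree.

Embed $X$ in a projective space. For a tuple $b$ of $\dim X-1$ forms of a fixed large degree $\delta\ge2d$, let $C_b\subset X$ be their common zero locus. By Bertini's theorem \cite{KA}, there is $b_0$ such that $C_{b_0}$ is a smooth geometrically connected curve containing $y^-$. Let $g$ be its genus. Take a general form $\lambda$ of large degree over $N'$, and put $R_b=C_b\cap\{\Nm_{N'/K}\lambda=0\}$. Then $R_{b_0}$ is \'etale of degree greater than $2g$, lies in $Y$, and avoids $y^-$. These properties persist for $b$ near $b_0$. When $R_b$ is \'etale it is an $N'$-scheme, namely the zero locus of $\lambda$ on $C_{b,N'}$.

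Consider the scheme of couples $(b,y)$ with $y^-\subset C_b$ and $y\in C_b(E^-)$. Near $(b_0,y^-)$ it carries the family of line bundles $\OO_{C_b}(R_b+y-y^-)$. Their first cohomology vanishes, so the section $1$ at $(b_0,y^-)$ extends to a family of sections $f_{b,y}$. As $(b,y)$ tends to $(b_0,y^-)$ over $K_v$, the zero scheme of the section $f_{b,y}$ tends to $R_{b_0}$, and $W(f_{b,y})$ tends to $1$.

We now make four choices in turn, each sufficiently accurate in terms of the previous ones.
\begin{enumerate}
\item For $v\in\Sigma$, choose a closed immersion $y_v\in C_{b_0}(E^-\otimes K_v)$ that is close to $y^-$ and disjoint from it.
\item By Claim 2 and weak approximation in $R_{E^+/K}P$, apply a move over $K$ after which $y^+$ is close to each $y_v$ and $u$ is close to $1$ at $\Sigma$.
\item Vanishing on $y^+\cup y^-$ imposes $2d$ independent linear conditions on forms of degree $\delta$. Their solution space varies continuously with $y^+$. So we can choose $b$ over $K$, close to $b_0$ at $\Sigma$, with $y^+\cup y^-\subset C_b$.
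\item The system $|R_b+y^+-y^-|$ is very ample, so its incidence variety is geometrically irreducible. Hilbert's irreducibility theorem holds with weak approximation and with linear disjointness from a given finite extension \cite{Ek}. We get a section $f$ over $K$, close to $f_{b,y^+}$ at each $v\in\Sigma$, whose zero scheme is one closed point $y_0$ with $K(y_0)$ linearly disjoint from $N$.
\end{enumerate}
Then $z$ is rationally equivalent to $y_0-R_b$. By Weil reciprocity, $([y_0]-[R_b],uW(f))$ is a pair. At each $v\in\Sigma$, both $y_0$ and $R_b$ are close to $R_{b_0}$, and $uW(f)$ is close to $1$. Lemma \ref{lem:close} proves the claim.

\medskip
We now bring in $Z$. Write $K'=E^+$. The variety $Z$ has a point over $E^-$. It also has one over $K'$, by \eqref{eq:Zsplit}. Indeed, $K'\otimes K_v\cong E^-\otimes K_v$ for $v\in\Sigma$. Any other place with $m_v>1$ is real with $Y(K_v)=\emptyset$, and $K'$ is complex above it because $K'$ splits $Y$.

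Let $U\subset Z$ be a dense open set on which $j$ is defined and with $\Pic\overline U=0$. Choose $x^-\in U(E^-)$. As $Z_{K'}$ is rational, we can choose $x^+\in U(K')$ arbitrarily close to $x^-$ at $\Sigma$, under the isomorphisms that give $y^+\approx_uy^-$.

Dualizing $0\to\overline K[U]^*/\overline K^*\to\Div_{\overline Z\setminus\overline U}\to\Pic\overline Z\to0$ gives a sequence of tori $1\to S_U\to P_U\to T_U\to1$. The map $j$ extends to $X$ in codimension one, so it induces compatible maps $P_U\to P$ and $T_U\to T$. The cycle $[x^+]-[x^-]$ defines a point of $T_U(K)$ that is close to $1$ at $\Sigma$. Since $\overline Z$ is a product of projective spaces, $S_U$ is quasi-trivial. By Hilbert's Theorem 90 and weak approximation for $S_U$, this point lifts to a point of $P_U(K)$ close to $1$ at $\Sigma$. Let $u'\in P(K)$ be the image of the lift. Lemma \ref{lem:close} gives $jx^+\approx_{u'}jx^-$ at each $v\in\Sigma$, under the same isomorphisms.

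As $E^-$ is an $N$-algebra, $y^-=q(a)jx^-$ with $a\in P(E^-)$. Write $y^+=t\cdot jx^+$ with $t\in T(K')$, and put $u_1=u\Nm(a)/u'\in P(K)$. Then $\Nm t=q(u_1)$. Moreover, for each $v\in\Sigma$ the point $t$ has a lift $t_v\in P(K'\otimes K_v)$ with $\Nm t_v=u_1$.

\medskip
\textbf{Claim 4:} We have $t\in q(P(K'))$.

\textbf{Proof:} Outside $\Sigma$ the decomposition groups are cyclic, so the local groups $\HH^1(\cdot,S)$ vanish. By Lang's theorem, the local lifts of $t$ can be taken integral at almost all places. So the $t_v$ extend to a lift $t_\A\in P(\A_{K'})$. Choose also a lift $t_N\in P(NK')$. The quotient $t_\A/t_N$ lies in $S(\A_{NK'})$ and defines a class $\beta'\in\hH^0(G,S_*\otimes C_{NK'})$. In the exact sequence
$$\hH^0(G,S(\A_{NK'}))\to\hH^0(G,S_*\otimes C_{NK'})\to\HH^1(G,S(NK'))=\HH^1(K',S),$$
the image of $\beta'$ is, up to sign, the class of $t$.

The norm $\beta\in\hH^0(G,S_*\otimes C_N)$ of $\beta'$ is represented by $\Nm(t_\A)/u_1\in S(\A_K)$, whose components at $\Sigma$ are trivial. So $\beta$ corresponds, under the Tate--Nakayama isomorphism, to a sum of corestrictions from cyclic subgroups in $\hH^{-2}(G,S_*)$. By Lemma \ref{lem:disjoint}, $\beta'$ corresponds to the same element. Every cyclic subgroup of $G$ is a decomposition group for $NK'/K'$. Hence $\beta'$ comes from $\hH^0(G,S(\A_{NK'}))$, and the class of $t$ is trivial.

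\medskip
It follows that $z$ is rationally equivalent to $[jx^+]-[jx^-]$. This is the image of $[x^+]-[x^-]\in A_0(Z)$ under the correspondence given by the graph of $j$. It vanishes by Proposition \ref{prop:Z}.
\end{proof}

\subsection{The obstructions in terms of Galois groups}

We use the notation $V$, $D_V$, $I_V$ of the introduction and define $\fh$ by \eqref{eq:h} with $I=T_*$. For the multinorm one torus, this is the lattice $I$ of the introduction.

\begin{theorem}\label{thm:main}
Let $K$ be a number field. Let $Y$ be a multinorm variety $Y_c$, or more generally any torsor under a $K$-torus $T$, and let $X$ be a smooth projective compactification of $Y$. Consider the maps $\fh(I_V)\xrightarrow{\iota}\fh(D_V)\xrightarrow{\varepsilon}\fh(\Z)$.
\begin{enumerate}
\item The sequence \eqref{eq:CTS} is an exact sequence of finite groups. The characteristic maps embed $A_0(X)$ in $\fh(I_V)$ and $A_0(X_{K_v})$ in $\fh(\Z[G/G_v])$.
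\item We have
$$\Sha A_0(X)\cong\ker\iota,\qquad A(T)\cong\im\varepsilon,$$
$$\HH^1(K,\Pic\overline X)^\vee\cong\fh(\Z),\qquad\Sha(T)\cong\coker\varepsilon .$$
\item If $Y(K_v)\neq\emptyset$, then $A_0(X_{K_v})\cong\fh(\Z[G/G_v])$. If this holds for all $v$, then $A_0(X)\cong\fh(I_V)$, and the last map of \eqref{eq:CTS} has image $A(T)$ and cokernel $\Sha(T)$.
\end{enumerate}
\end{theorem}

\begin{proof}
All the groups are birational invariants, so we take $X$ as in Section \ref{sec:char}. Let $M$ be a $G$-lattice. The image of $\HH_1(G,P_*\otimes M)$ in $\HH_1(G,I\otimes M)$ is the denominator of \eqref{eq:h}. One inclusion is Shapiro's lemma, and the other holds because $P_*^B\to I^B$ is onto for every $B$. If $\hH^{-1}(B,M)=0$ for all $B\le G$, then $\hH^{-1}(G,P_*\otimes M)=0$, and we obtain
\begin{equation}\label{eq:hS}
\fh(M)\cong\hH^{-1}(G,S_*\otimes M).
\end{equation}
This applies to permutation lattices. It applies to $I_V$ as well: each element of $B$ fixes a point of some $G/G_v$ with $v\in V$, so $\HH_1(B,D_V)\to\HH_1(B,\Z)$ is onto.

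Let $D=\bigoplus_v\Z[G/G_v]$, the sum being over all places, and let $D^0=\ker(D\to\Z)$. Tate's theorem \cite{Tate} identifies the cohomology sequence of $S_*\otimes(D^0\to D\to\Z)$ with that of $S_*\otimes(N^*\to\A_N^*\to C_N)$, shifted by two. By the choice of $V$, we have $D^0\cong I_V\oplus\bigoplus_{v\notin V}\Z[G/G_v]$. The summands with $v\notin V$ contribute nothing to $\hH^{-1}(G,S_*\otimes\cdot)$, since their groups $G_v$ are cyclic. Thus $\fh(I_V)\to\fh(D_V)\to\fh(\Z)$ is exact and isomorphic to
\begin{equation}\label{eq:PT}
\HH^1(K,S)\to\bigoplus_v\HH^1(K_v,S)\to\HH^1(K,\widehat S)^\vee .
\end{equation}
The first map of \eqref{eq:PT} has kernel $\Sha(S)$. The second has image $A(T)$ and cokernel $\Sha(T)$, by \cite[\S8]{CTS77}.

The embeddings and the finiteness in (1) now follow from Theorems \ref{thm:local} and \ref{thm:global} and Remark \ref{rem:real}. These results also identify $\Sha A_0(X)$ with $\Sha(S)\cap\im\Phi$.

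By Hilbert's irreducibility theorem there is a point $y\in Y(K')$ with $K'$ linearly disjoint from $N$. The group $\Sha(S)$ is the image of $\hH^0(G,S_*\otimes C_N)$. By Lemma \ref{lem:disjoint}, it therefore consists of corestrictions from $\HH^1(K',S)$. These are the classes $\Phi([K',ty]-[K',y])$ with $t\in T(K')$. So $\Sha(S)\subset\im\Phi$, which completes the proof of (2).

Exactness of \eqref{eq:CTS} at the local term is the theorem of Liang \cite{Liang} recalled in the introduction. The completions can be dropped because the groups are finite. This proves (1).

If $Y$ has a point $y$ over $K_v$, the cycles $[ty]-[y]$ show that $\Phi$ is onto over $K_v$. If this holds at all places, we compare \eqref{eq:CTS} with \eqref{eq:PT} and find that $\Phi$ is onto over $K$. This proves (3).
\end{proof}

\section{Applications}\label{sec:app}

The formula for $\Sha A_0(X_c)$ does not involve $c$. When the local groups vanish, the same is true of the whole Chow group.

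\begin{corollary}\label{cor:cyclic}
If all decomposition groups of $N/K$ are cyclic, then $A_0(X_c)\cong\fh(I_V)$ for every $c\in K^*$, locally soluble or not.
\end{corollary}

\begin{proof}
We have $\fh(D_V)=0$ by \eqref{eq:hS}. Apply Theorem \ref{thm:main}(1) and (2).
\end{proof}

For one Galois extension, Tate showed that $\Sha(T)$ is the cokernel of $\bigoplus_v\HH_2(G_v,\Z)\to\HH_2(G,\Z)$. The obstruction for rational equivalence is given by the same formula one degree higher.

\begin{corollary}
Let $N/K$ be Galois with group $G$, and let $X_c$ be a smooth projective model of $\Nm_{N/K}(\Xi)=c$. For every $c\in K^*$,
$$\Sha A_0(X_c)\cong\coker\Big(\bigoplus_v\HH_3(G_v,\Z)\to\HH_3(G,\Z)\Big).$$
If $G=(\Z/\ell)^3$ with $\ell$ an odd prime, and all decomposition groups are cyclic, then $A_0(X_c)\cong\Z/\ell$ for every $c$, although all the groups $A_0(X_{c,K_v})$ vanish.
\end{corollary}

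\begin{proof}
Here $I$ is the augmentation ideal. As in \cite{CTS77}, a presentation $0\to S'\to\Z[G]^k\to I\to0$ has $\HH^1(B,S')=\hH^{-1}(B,\Z)=0$ for all $B$. So \eqref{eq:hS} holds with $S'$ in place of $S_*$. Then $\ker\iota$ is the cokernel of $\bigoplus_v\hH^{-2}(G_v,S')\to\hH^{-2}(G,S')$, and $\hH^{-2}(B,S')=\HH_3(B,\Z)$.

In the example, this cokernel is dual to the group of classes in $\HH^4(G,\Z)\cong(\Z/\ell)^7$ that vanish on all cyclic subgroups. The group $\HH^4(G,\Z)$ is spanned by $\operatorname{Sym}^2\HH^2(G,\Z)$ and by the Bockstein of the product of a basis of $\HH^1(G,\Z/\ell)$. The first subgroup has rank $6$ and is detected on cyclic subgroups. The last class vanishes on all of them. We conclude by Corollary \ref{cor:cyclic}.
\end{proof}

\begin{remark}
The hypothesis of Theorem \ref{thm:main}(3) cannot be dropped for general torsors. Let $F$ be a $p$-adic field with $p$ odd. Let $T_1$ be the norm one torus of its biquadratic extension, and let $Y$ be the product of $T_1$ with the non-trivial torsor under a quadratic norm one torus. Then $\HH^1(F,S)\cong\HH_2((\Z/2)^2,\Z)=\Z/2$, and this group comes from the factor $T_1$. Every closed point of $Y$ has even degree, so over its residue field $T_1$ is split by a cyclic extension. Hence $\Phi=0$, and Theorem \ref{thm:local} gives $A_0(X)=0$.
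\end{remark}

\end{document}
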